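# The Optimal Complexity of General Convex Optimization with Line Searches and a Self-Concordant Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear function is to be minimized to relative error $\epsilon$ over a convex body that has asphericity $\kappa$ about a known interior point. Subgradient methods need about $(\kappa/\epsilon)^2$ line searches. Interior-point methods need $O(\sqrt\nu\,\ln(\nu\kappa/\epsilon))$ Newton steps, given a self-concordant barrier with parameter $\nu$. We allow an algorithm both kinds of information, including barrier derivatives of every order, and show that the number of oracle calls required is of exact order $\sqrt\nu\,\ln\big(1+\kappa^2/(\epsilon^2\sqrt\nu)\big)$. In particular, neither classical bound can be improved in the worst case by a method that treats the barrier as a black box, even with randomization.

## 1. Introduction

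Two iteration bounds are available for convex optimization when a strictly feasible point is known. One belongs to subgradient methods that replace projections by line searches. The other belongs to interior-point methods. We prove that each is optimal in its own range of parameters, and we determine the complexity in between.

Let $Q\subset\mathbb R^d$ be compact and convex, let $c\neq0$, and consider
$$z^*:=\min\{\langle c,p\rangle \mid p\in Q\}.$$
A general convex program with bounded feasible region takes this form after its objective is moved into the constraints. Assume a point $e$ and scalars $r,\kappa$ are known for which
$$B(e,r)\subseteq Q\subseteq B(e,\kappa r).$$
As in Renegar [17], the *error* of $p\in Q$ is $(\langle c,p\rangle-z^*)/(\langle c,e\rangle-z^*)$.

A *$\nu$-barrier* for $Q$ is a $C^3$ function $F$ on $\operatorname{int}Q$ that has positive definite Hessian, tends to $\infty$ at the boundary, and satisfies
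$$|D^3F[h,h,h]|\le2\,(D^2F[h,h])^{3/2},\qquad |DF[h]|\le(\nu\,D^2F[h,h])^{1/2}. \tag{1.1}$$

Renegar's radial subgradient method reaches error $\epsilon$ with about $\kappa^2/\epsilon^2$ line searches [17]; Grimmer [6] removed a logarithmic term from that bound. Path-following reaches it with $O(\sqrt\nu\ln(\nu\kappa/\epsilon))$ Newton steps [12, 16]. We consider an oracle strong enough to serve both methods.

A *call* names a half-line and a point $p$ on it. The half-line must start at $e$ or at a point already reported to be interior. The oracle returns:

- the point $b$ where the half-line leaves $Q$, together with the germ of $Q$ at $b$;
- whether $p\in\operatorname{int}Q$, and if so, the germ of $F$ at $p$.

(Two sets or functions have the same germ at a point if they agree near it.) One call thus provides an exact line search, a normal cone, and all derivatives of $F$ at $p$.

Algorithms know $d,c,e,r,\kappa,\nu,\epsilon$. They may randomize, and their computation and memory are unrestricted. Let $\mathrm{Comp}(\nu,\kappa,\epsilon)$ be the least number of calls with which some algorithm, on every instance in every dimension, outputs a feasible point of error at most $\epsilon$ with probability at least $2/3$. Put
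$$\Lambda:=\kappa^2/\epsilon^2 .$$

**Theorem 1.1.** *There are absolute constants $\nu_0,\kappa_0,\beta>0$ such that for all $\nu\ge\nu_0$, $\kappa\ge\kappa_0$ and $0<\epsilon\le1/2$,*
$$\mathrm{Comp}(\nu,\kappa,\epsilon)\ \ge\ \beta\sqrt\nu\,\ln\!\big(1+\Lambda/\sqrt\nu\big).$$
*The bound holds for instances of dimension $O(\nu)$, and even if $z^*$ is given.*

For $\Lambda\le\sqrt\nu$, a subgradient method matches this bound. For larger $\Lambda$ it is matched by the following algorithm, in which subgradient steps supply a warm start for Newton steps. Normalize $e=0$, $r=1$, $\|c\|=1$, and define
$$\bar\kappa:=\min\{\kappa,\nu^{1/4}\},\quad \theta:=\frac{\bar\kappa}{2\nu^{1/4}},\quad w:=\frac\nu\theta,\quad \lambda_0:=\frac{\nu}{\bar\kappa^2},\quad \lambda_1:=\frac\nu{\kappa^2},$$
$$\Psi_\lambda(p):=F(p)-w\ln(1-\langle c,p\rangle)+\tfrac\lambda2\|p\|^2 .$$
The domain of $\Psi_\lambda$ is the interior of $Q^-:=Q\cap\{\langle c,p\rangle\le1\}$.

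---

**Algorithm A**

1. From $p=0$, take $\lceil192\sqrt\nu\rceil$ steps $p\leftarrow p-\frac\theta4\hat g$. If $p\in\operatorname{int}Q^-$, then $\hat g=\nabla\Psi_{\lambda_0}(p)/\max\{\|\nabla\Psi_{\lambda_0}(p)\|,4w\}$. Otherwise $\hat g$ is a unit outer normal to $Q^-$ where the segment $[0,p]$ meets its boundary.
2. Choose $\hat p$ uniformly among the queried iterates in $\operatorname{int}Q^-$ with $\|\nabla\Psi_{\lambda_0}\|\le4w$. Let $g=\nabla\Psi_{\lambda_0}(\hat p)$. Follow the minimizers of $\Psi_{\lambda_0}-(1-\eta)\langle g,\cdot\rangle$ from $\eta=0$ to $\eta=1$.
3. Follow the minimizers of $\Psi_\lambda$ from $\lambda=\lambda_0$ down to $\lambda=\lambda_1$.
4. Follow the minimizers of $\Psi_{\lambda_1}+\eta\langle c,\cdot\rangle$ as $\eta$ increases from $0$.

---

The Newton steps in stages 2–4 are specified in §3. The output is the best feasible iterate.

**Theorem 1.2.** *For all $\nu,\kappa\ge1$ and $0<\epsilon\le1/2$,*
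$$\mathrm{Comp}(\nu,\kappa,\epsilon)=O\Big(\sqrt\nu\,\ln\!\big(1+\Lambda/\sqrt\nu\big)\Big).$$
*When $\Lambda\ge\sqrt\nu$, Algorithm A attains this bound.*

The theorems have three consequences for large $\nu$ and $\kappa$.

- If $\kappa/\epsilon\ge\nu^{1/3}$, the complexity is of order $\sqrt\nu\ln(\nu\kappa/\epsilon)$. Thus short-step path-following is optimal. Long steps, momentum and higher derivatives gain at most a constant factor.
- If $\kappa/\epsilon\le\nu^{1/4}$, the complexity is of order $\kappa^2/\epsilon^2$. Here the barrier is of no help, and subgradient methods are optimal.
- No bound $O(\nu^a\kappa/\epsilon)$ with $a<1/4$ holds, as is seen by taking $\Lambda=\sqrt\nu$. So the accelerated rate obtained for hyperbolic programs in [18], with its logarithmic dependence on the degree, does not extend to general barriers.

The lower bound rests on two facts. A constraint that is far from active can be removed *exactly* from a logarithmic barrier, at the cost of a constant factor in $\nu$. And a simplex with $O(\nu)$ vertices has room to conceal about $\sqrt\nu$ such constraints for each halving of the error.

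Section 2 contains the tools for the lower bound, and §3 those for the algorithm. Sections 4 and 5 construct hard instances with $\kappa=5$, for moderate and for extremely small errors. Section 6 passes to arbitrary $\kappa$ and proves both theorems.

Our results concern the black-box model. They say nothing about linear or semidefinite programs given by explicit data, since the germ of an analytic barrier determines the whole problem. Nor do they cover methods that evaluate the conjugate barrier.

The earlier lower bounds for interior-point methods that we know of apply to particular classes of trajectories. They include bounds for long-step primal-dual methods [19], short-step methods [14], and methods that track a central path [1, 4]. We know of no earlier bound in terms of $\nu$ that applies to all algorithms. Lower bounds for other projection-free oracles appear in [7, 20].

The chain of successively revealed constraints is the device of Nemirovski and Yudin [9], and hiding it by randomization goes back to Nemirovski [8]. The bound for Euclidean ball oracles in [3] suggests only the exponent $1/3$ for $\nu$. Our simplex plays a role like that of the wall with which Bubeck et al. [2] raised a parallel lower bound from exponent $1/3$ to $1/2$. In the upper bound, switching between objective and constraint steps is due to Polyak [15], and estimating path length by Cauchy–Schwarz follows [5, 13].

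Throughout, $C$ denotes an absolute constant that may change from line to line.

## 2. Key Theory

The first lemma allows a barrier to be assembled from local pieces.

**Lemma 2.1.** *Let $\Omega$ be a bounded open convex set, and let $\Phi\in C^\infty(\Omega)$ tend to $\infty$ at the boundary. Suppose that near each point, $\Phi=H+G$, where $H$ has positive definite Hessian and satisfies (1.1) with parameter $\vartheta$. Suppose also that at the point, with $\|h\|_H^2:=D^2H[h,h]$,*
$$|DG[h]|\le C\sqrt\vartheta\,\|h\|_H,\qquad D^2G[h,h]\ge-\tfrac34\|h\|_H^2,\qquad |D^3G[h,h,h]|\le C\|h\|_H^3 .$$
*Then $16(2+C)^2\,\Phi$ is an $O(\vartheta)$-barrier for $\bar\Omega$.*

**Proof:** We have $D^2\Phi[h,h]\ge\|h\|_H^2/4$. Hence
$$|D^3\Phi|\le8(2+C)(D^2\Phi)^{3/2},\qquad |D\Phi|\le2(1+C)\sqrt\vartheta\,(D^2\Phi)^{1/2}.$$
Multiplying $\Phi$ by $16(2+C)^2$ gives (1.1). □

The second lemma is standard [12]. We include the proof because we use the minimizer.

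**Lemma 2.2.** *Let $\Phi(p,y)$ be a $C^\infty$ $\vartheta$-barrier for a compact convex set. Then $F(p):=\min_y\Phi(p,y)$ is a $C^\infty$ $\vartheta$-barrier for the projection of that set, and the minimizer $y(p)$ is smooth.*

**Proof:** Smoothness follows from $\nabla_y\Phi(p,y(p))=0$ and the implicit function theorem. Put $\hat h=(h,Dy[h])$. Differentiating the identity gives $D^2\Phi[\hat h,(0,\cdot)]=0$. Therefore the first three derivatives of $F$ along $h$ equal those of $\Phi$ along $\hat h$. If $p$ approaches the boundary of the projection, then $(p,y(p))$ approaches the boundary of the set, so $F(p)\to\infty$. □

The third lemma concerns a search game. Distinct integers $k_1,\dots,k_m\in\{1,\dots,n\}$ are drawn uniformly, where $m\le n/4$. A player may adaptively *request* a value $k_i$, or *probe* a pair $(i,k)$ to learn whether $k_i=k$. An index is *disclosed* once it has been requested or successfully probed. A *hit* is a successful probe of an undisclosed index.

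**Lemma 2.3.** *If at most $P$ probes are made, the expected number of hits is at most $6P/n$.*

**Proof:** Call a probe of index $i$ *early* if fewer than $n/4$ probes of $i$ precede it. Condition on all answers before an early probe and on all $k_{i'}$ with $i'\ne i$. If $i$ is undisclosed, $k_i$ is then uniform on at least $n/2$ values. So an early probe is a hit with probability at most $2/n$. At most $4P/n$ indices receive a probe that is not early, and each index yields at most one hit. □

## 3. Groundwork for the Analysis of Algorithm A

Let $\Psi$ be a barrier plus a convex quadratic function, with minimizer $p^*$. Write $\|\cdot\|_p$ and $\|\cdot\|_p^*$ for the norm and dual norm defined by $\nabla^2\Psi(p)$. The *decrement* at $p$ is $\|\nabla\Psi(p)\|_p^*$. We use the following facts from [10, §§4.1–4.2].

- If $s=\|p'-p\|_p<1$, then $p'$ is in the domain and $\nabla^2\Psi(p')\preceq(1-s)^{-2}\nabla^2\Psi(p)$.
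- If the decrement is $\delta<1$, then $\|p^*-p\|_p\le\delta/(1-\delta)$. A Newton step gives decrement at most $(\delta/(1-\delta))^2$.
- A $\vartheta$-barrier $F$ for $Q$ satisfies $\langle\nabla F(p),p'-p\rangle\le\vartheta$ for all $p'\in Q$.

In particular, a Newton step reduces decrement $1/4$ to at most $1/9$.

Let $p(\eta)$ minimize $\Psi+\eta\langle g,\cdot\rangle$. To *follow* this path from a point $p$ of decrement at most $1/9$, increase $\eta$ by $5/(36\|g\|^*_p)$, take one Newton step, and repeat. The last increase is shortened if the path has a prescribed end.

**Lemma 3.1.** *Following the path keeps the decrement at most $1/9$. Passing from $\eta_0$ to $\eta_1$ takes at most $1+11L$ steps, where*
$$L:=\int_{\eta_0}^{\eta_1}\|g\|^*_{p(\eta)}\,d\eta\ \le\ \big((\eta_1-\eta_0)\,\langle g,p(\eta_0)-p(\eta_1)\rangle\big)^{1/2}.$$

**Proof:** For every $\eta$ passed during a step from $p$, the decrement at $p$ is at most $\frac19+\frac5{36}=\frac14$. This proves the first claim. It also gives $\|p(\eta)-p\|_p\le\frac13$, so $\|g\|^*_{p(\eta)}\ge\frac23\|g\|_p^*$. Each full step therefore contributes at least $5/54>1/11$ to $L$.

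Since $p'(\eta)=-\nabla^2\Psi(p(\eta))^{-1}g$, the integral of $(\|g\|^*_{p(\eta)})^2$ equals $\langle g,p(\eta_0)-p(\eta_1)\rangle$. Apply Cauchy–Schwarz. □

In stage 3, each step multiplies $\lambda$ by $1-1/(20\sqrt\nu)$, stopping at $\lambda_1$, and then takes one Newton step.

For the subgradient steps we need two inequalities. If $p_0=0$, $p_{k+1}=p_k-s\hat g_k$ and $\|\hat g_k\|\le1$, then expanding $\|p_{k+1}-u\|^2$ gives
$$\sum_{k<J}\langle\hat g_k,p_k-u\rangle\le\frac{\|u\|^2}{2s}+\frac{Js}2 . \tag{3.1}$$
Next, let $S\supseteq B(0,1)$ be a convex body, let $p^*\in S$, and put $u=(1-\theta)p^*$ with $0\le\theta\le1$. If $p\notin\operatorname{int}S$ and $\hat g$ is a unit outer normal at the boundary point $b\in[0,p]$, then
$$\langle\hat g,p-u\rangle\ge(1-\theta)\langle\hat g,b-p^*\rangle+\theta\langle\hat g,b\rangle\ge\theta . \tag{3.2}$$

**Lemma 3.2.** *Let $p^*$ minimize $\Psi_{\lambda_0}$. The point $\hat p$ of Algorithm A is well defined, and $\mathbb E\,\langle g,\hat p-p^*\rangle\le8\nu$.*

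**Proof:** The function $\Psi_0$ is a $(\nu+w)$-barrier for $Q^-\supseteq B(0,1)$. If $\bar\kappa=\kappa$, then $\|p^*\|\le\bar\kappa$. Otherwise $w=2\nu$, and $\lambda_0\|p^*\|^2=\langle\nabla\Psi_0(p^*),-p^*\rangle\le3\nu$. In both cases $\|p^*\|^2\le3\bar\kappa^2$.

Let $p\in\operatorname{int}Q^-$ and $g_p:=\nabla\Psi_{\lambda_0}(p)$. For $\|v\|\le1$,
$$\langle g_p,v-p\rangle\le\nu+w+\lambda_0/4\le2w .$$
Thus $\langle g_p,p\rangle\ge\|g_p\|-2w$. Put $a(p):=\langle g_p,p-p^*\rangle\ge0$ and $u:=(1-\theta)p^*$. Since $\theta\le\frac12$,
$$\langle g_p,p-u\rangle=(1-\theta)a(p)+\theta\langle g_p,p\rangle\ge\tfrac12a(p)+\theta(\|g_p\|-2w).$$

Call an iterate *eligible* if it can be chosen as $\hat p$. At an eligible iterate, $\langle\hat g,p-u\rangle\ge a(p)/(8w)-\theta/2$. At any other iterate, $\langle\hat g,p-u\rangle\ge\theta/2$, by the last display or by (3.2).

The number of steps is $J\ge192\sqrt\nu=48\bar\kappa^2/\theta^2$, so the right side of (3.1) is at most $J\theta/4$. If $J'$ iterates are eligible, then
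$$\frac1{8w}\sum_{\text{eligible}}a(p)\le\theta\,(J'-J/4).$$
Hence $J'\ge J/4$, and the average of $a$ over eligible iterates is at most $8w\theta=8\nu$. □

## 4. Family 1: When the Accuracy Is Moderate

Fix integers $N,m$ with $40\le m\le N^2$, and put
$$n:=10^5N^2,\qquad q:=\exp(-1/N),\qquad t_i:=q^{2i},\qquad a_i:=q^{-i},\qquad R:=4\sqrt N .$$
Let $M:=\sum_{i=1}^mq^i$ and $\Delta:=\{y\in\mathbb R^n\mid y\ge0,\ \sum_ky_k\le M\}$. Given distinct coordinates $k_1,\dots,k_m$, define
$$\sigma_i(x,t):=x_{k_i}+a_i(t-t_i).$$
For $K\subseteq\{1,\dots,m\}$, let
$$Q_K:=\{(x,t)\mid \|x\|\le R,\ \operatorname{dist}(x,\Delta)\le t\le R,\ \sigma_i\ge0\text{ for }i\in K\}.$$

The instance is to minimize $t$ over $Q:=Q_{\{1,\dots,m\}}$, with $e=(0,R/2)$. The point with $x_{k_i}=q^i$, all other coordinates zero, and $t=0$ is feasible, because $\|x\|^2\le N/2$. So $z^*=0$. On $B(e,R/4)$ we have $t\ge1+\|x\|$, which implies all the constraints. Thus
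$$B(e,R/4)\subseteq Q\subseteq B(e,5R/4),\qquad 0\le t\le R\ \text{ on }Q. \tag{4.1}$$

We construct the barrier in the variables $(x,y,t)$, writing $v:=x-y$. Let
$$H_0:=-\sum_k\ln y_k-\ln\Big(M-\sum_ky_k\Big)-n\ln(t^2-\|v\|^2)-\ln(R^2-\|x\|^2)-\ln(R-t).$$
This is a $4n$-barrier on its natural domain with $t>0$. Let $\Omega_K$ be the part of that domain where $\sigma_i>0$ for all $i\in K$. Its projection to $(x,t)$ is $\operatorname{int}Q_K$.

Fix a $C^\infty$ function $\psi:(0,\infty)\to[0,\infty)$ with $\psi(s)=-\ln s$ for $s\le\frac14$ and $\psi(s)=0$ for $s\ge\frac12$. Define
$$r_i:=\sqrt{(t-t_i)^2+t^2/N^2},\qquad \rho_i:=y_{k_i}+a_ir_i,\qquad \Phi_K:=\mu H_0+\sum_{i\in K}\psi(\sigma_i/\rho_i),$$
where $\mu\ge1$ is an absolute constant chosen below. Where $\sigma_i>\rho_i/2$, the $i$th constraint leaves no trace in $\Phi_K$.

**Proposition 4.1.** *For suitable $\mu$, a fixed absolute multiple of $\Phi_K$ is an $O(N^2)$-barrier for $\bar\Omega_K$, for every $K$.*

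**Proof:** The function $H_0$ is bounded below and $\psi\ge0$. At a boundary point, either $H_0$ blows up, or some $\sigma_i$ tends to $0$ while $\rho_i$ stays bounded away from $0$. Hence $\Phi_K\to\infty$ at the boundary.

For a direction $h=(\dot x,\dot y,\dot t)$, put $\dot v:=\dot x-\dot y$ and
$$|h|^2:=\sum_k(\dot y_k/y_k)^2+N^2(\dot t^2+\|\dot v\|^2)/t^2 .$$
The Hessian of $-\ln(t^2-\|v\|^2)$ has eigenvalues $2/(t\pm\|v\|)^2$ and $2/(t^2-\|v\|^2)$, all at least $1/(2t^2)$. Hence $D^2H_0[h,h]\ge|h|^2$.

Let
$$\omega_i:=|\dot y_{k_i}|/y_{k_i}+N|\dot v_{k_i}|/t+|\dot t|/r_i .$$
Write $t=q^{2\xi}$ with $\xi\in\mathbb R$. Since $|1-\exp(-s)|\ge\min\{|s|,1\}/2$ for all real $s$,
$$|1-t_i/t|\ge\min\{|i-\xi|/N,\ 1/2\}. \tag{4.2}$$
Consequently $t^2/r_i^2\le N^2/(1+(i-\xi)^2)+4$, and so $\sum_it^2/r_i^2\le5N^2+4m\le9N^2$. The $k_i$ are distinct, so
$$\sum_i\omega_i^2\le27|h|^2. \tag{4.3}$$

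The function $r_i$ is the norm of an affine function of $t$ whose slope has norm at most $\sqrt2$. Its $s$th derivative is therefore at most $9r_i^{1-s}$ in absolute value, for $s=1,2,3$. Also $\rho_i\ge y_{k_i}$ and $\rho_i\ge a_ir_i\ge t/N$. Along $h$, it follows that
$$|D^s\rho_i|\le9\rho_i\omega_i^s,\qquad |D\sigma_i|=|\dot y_{k_i}+\dot v_{k_i}+a_i\dot t|\le\rho_i\omega_i .$$
By the chain rule, $|D^s\ln\rho_i|\le C\omega_i^s$ everywhere. Likewise $|D^s\psi(\sigma_i/\rho_i)|\le C\omega_i^s$ wherever $\sigma_i/\rho_i\ge\frac14$. Here we use that the derivatives of $\psi$ vanish beyond $\frac12$.

Fix a point, and let $I$ be the set of $i\in K$ with $\sigma_i/\rho_i<\frac14$ there. Near the point, $\Phi_K=H+G$ with
$$H:=\mu H_0-\sum_{i\in I}\ln\sigma_i,\qquad G:=\sum_{i\in I}\ln\rho_i+\sum_{i\in K\setminus I}\psi(\sigma_i/\rho_i).$$
The function $H$ satisfies (1.1) with parameter $4\mu n+m$, and $\|h\|_H^2\ge\mu|h|^2$. By (4.3),
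$$|DG|\le C\sqrt m\,|h|,\qquad |D^2G|\le C|h|^2,\qquad |D^3G|\le C|h|^3,$$
with $C$ independent of $\mu$. Take $\mu\ge4C/3$ and apply Lemma 2.1. □

Let $F_K$ be the barrier for $Q_K$ obtained by Lemma 2.2, with minimizer $y_K(p)$. The barrier of the instance is $F:=F_{\{1,\dots,m\}}$. It has the following locality property:
$$\text{if }\sigma_i>\rho_i/2\text{ at }(p,y_K(p))\text{ for all }i\notin K,\text{ then }F=F_K\text{ near }p. \tag{4.4}$$
Indeed, the two lifted functions then agree near $(p,y_K(p))$, and a local minimizer of a convex function is global.

The next lemma says that a single point can test few coordinates.

**Lemma 4.2.** *Let $1\le j<m$.*

*(a) Suppose $K\supseteq\{1,\dots,j-1\}$ and $(x,t_{j+1})\in Q_K$. Then at most $12N^2$ coordinates $k\notin\{k_1,\dots,k_{j-1}\}$ satisfy $x_k\ge a_j(t_j-t_{j+1})$.*

*(b) Suppose $t>t_{j+1}$ and $x=y+v$, with $y\ge0$ and $\|v\|\le t$. The set*
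$$\mathcal S:=\{(i,k)\mid j+2\le i\le m,\ v_k\le-(t-t_i)/4\}$$
*has at most $91N^2$ elements. If $i\ge j+2$ and $(i,k_i)\notin\mathcal S$, then $\sigma_i>\rho_i/2>0$.*

**Proof:** (a) Let $t=t_{j+1}\le q^j$, and write $x=y+v$ with $y\in\Delta$ and $\|v\|\le t$. For $i<j$ we have $y_{k_i}\ge q^i-a_it-|v_{k_i}|$. The remaining coordinates of $y$ therefore sum to at most
$$\sum_{i\ge j}q^i+t\sum_{i<j}q^{-i}+t\sqrt j\ \le\ (N+1)q^j+Nq^j+Nq^j\ \le\ 4Nq^j .$$
The threshold $a_j(t_j-t_{j+1})=q^j(1-q^2)$ is at least $q^j/N$. A coordinate that reaches it has $y_k\ge q^j/(2N)$ or $v_k\ge q^j/(2N)$. At most $8N^2$ coordinates are of the first kind, and at most $4N^2$ of the second.

(b) Put $l=i-j-1\ge1$. By (4.2), $1-t_i/t\ge\min\{l/N,1/2\}$. So index $i$ occurs in at most $16t^2/(t-t_i)^2\le16(N^2/l^2+4)$ pairs. Summing and using $m\le N^2$ gives $|\mathcal S|\le91N^2$.

Moreover $t-t_i\ge t/N$, so $r_i\le\sqrt2\,(t-t_i)$. If $(i,k_i)\notin\mathcal S$, then
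$$\sigma_i-\rho_i/2\ge v_{k_i}+a_i(t-t_i-r_i/2)>\big(-\tfrac14+1-\tfrac1{\sqrt2}\big)(t-t_i)>0. \qquad\square$$

**Proposition 4.3.** *Draw the distinct coordinates $k_1,\dots,k_m$ uniformly. An algorithm making at most $m/40$ calls outputs a point of $Q$ with $t<t_m$ with probability at most $1/10$.*

**Proof:** Fix the random bits of the algorithm. If its output has $t<t_m$, append one call, at a point strictly between the output and $e$ that still has $t<t_m$. If the output is feasible, this point is interior.

We answer the calls while playing the game of Lemma 2.3, in rounds. At the start of a round, let $K$ be the set of disclosed indices and $j$ the smallest undisclosed index. Let the pending call name a half-line from $p_0$ and a point $p$. The round has three parts.

1. If the half-line meets the plane $t=t_{j+1}$ at a point $p'\in Q_K$, probe $(j,k)$ for the coordinates $k$ counted in Lemma 4.2(a).
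2. Request $k_j$ and $k_{j+1}$, and add $j,j+1$ to $K$. Let $b$ be the point where the half-line leaves $Q_K$.
3. At $b=(x,t)$, take $y$ to be the point of $\Delta$ nearest $x$, and probe the pairs in $\mathcal S$ with undisclosed index. If $p\in\operatorname{int}Q_K$, do the same at $p$ with $y=y_K(p)$.

The round is abandoned at its first hit, and the call then remains pending.

We claim that a completed round determines the oracle's answer, and that a point it reports as interior has $t>t_{j+1}$. By induction, $p_0$ has $t>t_{j+1}$, because $j$ never decreases. If $p'$ was tested in part 1 without a hit, then $\sigma_j(p')<0$. So the segment $[p_0,b]$ does not meet the plane, and $t>t_{j+1}$ along all of it. In particular, Lemma 4.2(b) applies in part 3.

With no hit in part 3, all undisclosed constraints are strict at $b$. Hence $Q=Q_K$ near $b$, and $b$ is the true exit point. If $p\notin\operatorname{int}Q_K$, then $p\notin\operatorname{int}Q$. Otherwise $p\in[p_0,b)$, and $F=F_K$ near $p$ by (4.4). This proves the claim.

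Run at most $\lfloor m/10\rfloor$ rounds. Each discloses at most three indices, so $j<m$ throughout. Each uses at most $12N^2+182N^2\le200N^2$ probes. By Lemma 2.3, the expected number of hits is at most $120mN^2/n$. By Markov's inequality, there are more than $m/40$ hits with probability less than $1/10$.

Otherwise, all calls are answered within $m/20+1\le\lfloor m/10\rfloor$ rounds. No point with $t<t_m$ is reported interior, so the output is not a point of $Q$ with $t<t_m$. □

## 5. Family 2: When the Accuracy Is Extreme

Family 1 uses one coordinate and one logarithm per constraint, which limits $m$ to about $\nu$. We now reuse coordinates. Steeper constraints allow each new logarithm to replace an old one.

Let $N\ge7$ and $m\ge40$ be arbitrary integers, and keep $n,q,t_i$ as before. Redefine
$$a_i:=4Nq^{-i},\qquad M:=\sum_{i=1}^ma_it_i\le4N^2,\qquad R:=8N^2 .$$
Draw $k_1,\dots,k_m$ independently and uniformly from $\{1,\dots,n\}$. For $0\le j\le m$, put
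$$L^j_k(t):=\sum_{i\le j,\ k_i=k}a_i\max\{t_i-t,0\}.$$
Let $Q_j$ consist of the $(x,t)$ with $\|x\|\le R$ and $t\le R$ for which some *witness* $y$ satisfies
$$y\ge L^j(t),\qquad \sum_ky_k\le M,\qquad \|x-y\|\le t .$$
These sets are convex and decrease with $j$. We minimize $t$ over $Q:=Q_m$, with $e=(0,R/2)$. Taking $x=y=L^m(0)$ shows $z^*=0$. The witness $y=0$ shows that (4.1) holds.

**Proposition 5.1.** *Each $Q_j$ has an $O(N^2)$-barrier $F_j$, determined by $k_1,\dots,k_j$, such that $(Q_j,F_j)$ and $(Q_m,F_m)$ agree on the half-space $t>t_j$.*

**Proof:** Put $\zeta_i:=t_i/(2N)$. The intervals $Z_i:=[t_i-\zeta_i,t_i+\zeta_i]$ are disjoint, and $Z_{i+1}$ lies below $t_i$. Fix a smooth convex function $\varphi$ with $\varphi(0)>0$ and $\varphi(s)=\max\{s,0\}$ for $|s|\ge1$. Then $0\le\varphi'\le1$ and $\varphi(s)\ge\max\{s,0\}$.

Define $\chi_k:=-\ln(y_k-L^j_k(t))$, except when $t\in Z_i$ for some $i\le j$ with $k_i=k$. In that case let
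$$\sigma:=y_k-L_k^{i-1}(t),\qquad \sigma':=\sigma+a_i(t-t_i),\qquad \rho:=\sigma+a_i\zeta_i\,\varphi\big((t-t_i)/\zeta_i\big),$$
$$\chi_k:=-\ln\sigma-\ln\sigma'+\ln\rho .$$
Near $Z_i$, the functions $\sigma$ and $\sigma'$ are affine, and $y_k-L_k^j(t)=\min\{\sigma,\sigma'\}$. Just outside $Z_i$ we have $\rho=\max\{\sigma,\sigma'\}$, so the two formulas agree there and $\chi_k$ is smooth. Inside $Z_i$,
$$\rho\ge\max\{\sigma,\sigma'\},\qquad \rho\ge\varphi(0)\,a_i\zeta_i .$$
For $t<t_i$, the second inequality uses $\sigma>a_i(t_i-t)$ and $\varphi(s)+|s|\ge\varphi(0)$.

Set
$$\Phi_j:=\sum_k\chi_k-\ln\Big(M-\sum_ky_k\Big)-\mu n\ln(t^2-\|x-y\|^2)-\ln(R^2-\|x\|^2)-\ln(R-t),$$
with $\mu\ge1$ an absolute constant. This tends to $\infty$ at the boundary, since $\chi_k\ge-\ln(y_k-L_k^j(t))$. Locally $\Phi_j=H+G$, where $H$ is a sum of standard barriers with total parameter $O(\mu n)$, and $G$ is either $0$ or a single term $\ln\rho$.

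In the latter case put $\alpha:=|D\sigma|/\sigma$, $\alpha':=|D\sigma'|/\sigma'$ and $\tau:=N|\dot t|/t$. Then $\|h\|_H^2\ge\alpha^2+\alpha'^2+\mu\tau^2$. The derivative $D\rho$ differs from each of $D\sigma$ and $D\sigma'$ by at most $a_i|\dot t|$. The lower bounds on $\rho$ therefore give
$$|D\rho|/\rho\le\min\{\alpha,\alpha'\}+C\tau,\qquad |D^s\rho|/\rho\le C\tau^s\quad(s=2,3).$$
Hence $|D^sG|\le C(\alpha+\tau)^s$ for $s=1,3$, and
$$D^2G\ge-\tfrac32\min\{\alpha,\alpha'\}^2-C\tau^2\ge-\tfrac34(\alpha^2+\alpha'^2)-C\tau^2 .$$
For $\mu$ large, Lemmas 2.1 and 2.2 produce $F_j$. On $t>t_j$, neither the lifted set nor $\Phi_m$ involves any index beyond $j$. □

**Proposition 5.2.** *The conclusion of Proposition 4.3 holds for Family 2 with the barrier $F_m$.*

**Proof:** Append a call as before, and again work in rounds. At the start of a round, $k_1,\dots,k_{j-1}$ are disclosed. The round discloses $k_j$ and $k_{j+1}$. Call the round *bad* if the pending half-line meets the plane $t=t_{j+1}$ at a point $p'=(x,t)$ of $Q_j$. After a bad round the call remains pending.

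If the round is not bad, then by the same induction as before, the half-line leaves $Q_{j+1}$ while $t>t_{j+1}$. Proposition 5.1 then determines the answer, and any point reported interior has $t>t_{j+1}$.

A bad round requires $p'\in Q_{j-1}$. Fix a witness $y$ for this, depending only on $k_1,\dots,k_{j-1}$. The nonnegative numbers $y_k-L_k^{j-1}(t)$ sum to at most
$$\sum_{i\ge j}a_it_i+t\sum_{i<j}a_i\le12N^2q^j .$$
If $y'$ witnesses $p'\in Q_j$, then $\|y-y'\|\le2t\le2q^j$. Also $y'_{k_j}-L^{j-1}_{k_j}(t)\ge a_j(t_j-t)\ge4q^j$. Hence $y_{k_j}-L^{j-1}_{k_j}(t)\ge2q^j$, which holds for at most $6N^2$ values of $k_j$.

Each round is thus bad with conditional probability at most $6N^2/n$. Among $\lfloor m/10\rfloor$ rounds, more than $m/40$ are bad with probability less than $1/10$. Conclude as in Proposition 4.3. □

## 6. Arbitrary Asphericity, and the Proofs of Theorems 1.1 and 1.2

Both families have asphericity $5$. A projective map exchanges accuracy for asphericity. We use the following result of Nesterov and Nemirovskii [12, Proposition 5.1.4]. There are absolute constants $C_1,C_2$ such that, for any $\vartheta$-barrier $F$ for $Q$, the function
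$$F^+(p,\tau):=C_1\big(F(p/\tau)-C_2\vartheta\ln\tau\big)$$
is a $C_1C_2\vartheta$-barrier for the closure of the cone $\{(p,\tau)\mid\tau>0,\ p/\tau\in Q\}$.

**Lemma 6.1.** *Let $\kappa\ge10$ and $\epsilon\le1/2$. Either family can be transformed into a family of the same dimension, with asphericity $\kappa$, an $O(N^2)$-barrier, and a common optimal value. An algorithm reaching error $\epsilon$ on the new family yields one reaching error $20\epsilon/\kappa$ on the old family, with the same number of calls.*

**Proof:** Translate $e$ to $0$, and scale $c$ so that $\langle c,p\rangle=2t/R-1$, which lies in $[-1,1]$ on $Q$. Put $s:=\kappa/10$, $\gamma:=1-1/s$, and
$$\Theta(p):=\frac p{1+\gamma\langle c,p\rangle},\qquad Q':=\Theta(Q).$$
The denominator lies in $[1/s,2]$ on $Q$. By (4.1), $B(0,R/8)\subseteq Q'\subseteq B(0,5sR/4)$, and the ratio of these radii is $\kappa$.

The body $Q'$ is the section $\tau=1-\gamma\langle c,p'\rangle$ of the cone over $Q$. So $F'(p'):=F^+(p',1-\gamma\langle c,p'\rangle)$ is an $O(N^2)$-barrier for it.

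The map $\Theta$ is a diffeomorphism between open half-spaces containing $Q$ and $Q'$, and it preserves segments. One call for $(Q,F)$ therefore answers a call for $(Q',F')$. If the named point lies outside the half-space containing $Q'$, it is not interior, and only the half-line matters.

The new optimal value is $-s$. If $p$ has error $\delta$, then $\Theta(p)$ has error $s\delta/(1+(s-1)\delta)$. If the latter is at most $\epsilon\le\frac12$, then $\delta\le2\epsilon/s=20\epsilon/\kappa$. □

**Proof of Theorem 1.1:** Choose an absolute constant $\beta_1\le1/3200$ so small that the barriers of Lemma 6.1 have parameter at most $\nu$ whenever $N\le\beta_1\sqrt\nu$. Put
$$N:=\lfloor\beta_1\min\{\sqrt\nu,\Lambda\}\rfloor,\qquad \ell:=\ln\big(2\max\{\Lambda/\sqrt\nu,1\}\big),\qquad m:=\lfloor\beta_1N\ell/6\rfloor .$$
For $\nu_0$ and $\kappa_0$ large, $m\ge40$ and $N\ge\frac12\beta_1\min\{\sqrt\nu,\Lambda\}$. Let $\delta:=20\epsilon/\kappa=20/\sqrt\Lambda$. In either family, a point of error at most $\delta$ has $t\le\delta R/2$. We show that $\delta R/2<t_m$ for a suitable family.

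Suppose $\ln\Lambda\le\sqrt\nu$. If $\Lambda\le\sqrt\nu$, then $m\le N$. Otherwise $\ell\le\ln\Lambda\le2N/\beta_1$, and $m\le N^2$. So Family 1 is available, and
$$(\delta R/2)^2=1600N/\Lambda\le\exp(-\ell)<\exp(-4m/N)=t_m^2 .$$

Suppose instead $\ln\Lambda>\sqrt\nu$, and use Family 2. Now $N<\ln\Lambda$ and $\ell\le\ln\Lambda$, so $t_m\ge\Lambda^{-1/4}$. For $\nu_0$ large,
$$\delta R/2=80N^2/\sqrt\Lambda\le80(\ln\Lambda)^2/\sqrt\Lambda<\Lambda^{-1/4}\le t_m .$$

By Lemma 6.1 and Proposition 4.3 or 5.2, an algorithm with at most $m/40$ calls succeeds with probability at most $1/10$ on some instance. Finally, $m$ is at least a constant multiple of $\min\{\sqrt\nu,\Lambda\}\,\ell$, and hence of $\sqrt\nu\ln(1+\Lambda/\sqrt\nu)$. The dimension is $n+1=O(\nu)$. All instances in a family share $c,e,r$ and $z^*$. □

**Proof of Theorem 1.2:** Normalize $e=0$, $r=1$, $\|c\|=1$. Then $z^*\le-1$. Let $\bar p$ be an optimal solution.

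Suppose first that $\Lambda\le\sqrt\nu$. Starting at $0$, take steps of length $\epsilon/2$. Use $\hat g=c$ at interior points and a unit outer normal at the exit point otherwise. Put $u=(1-\epsilon/2)\bar p$. At an interior iterate with error greater than $\epsilon$, we have $\langle c,p-u\rangle\ge\epsilon/2$. At a noninterior iterate, (3.2) gives the same bound for $\hat g$. By (3.1), this can continue for at most $4\Lambda$ steps, and $\Lambda=O(\sqrt\nu\ln(1+\Lambda/\sqrt\nu))$ in this range.

Now suppose $\Lambda\ge\sqrt\nu$, and run Algorithm A. Each step costs one call, and stage 1 takes $O(\sqrt\nu)$ steps.

By Lemma 3.2 and Markov's inequality, $\langle g,\hat p-p^*\rangle\le24\nu$ with probability at least $2/3$. The path in stage 2 runs from $\hat p$ to $p^*$, so by Lemma 3.1 it then takes $O(\sqrt\nu)$ steps.

Stage 3 is empty unless $\kappa>\nu^{1/4}$, in which case $\Psi_0$ is a $3\nu$-barrier. At a point of decrement at most $1/9$ for $\Psi_\lambda$, we have $\|\lambda p\|_p^*\le\frac19+\sqrt{3\nu}\le2\sqrt\nu$. Reducing $\lambda$ by a fraction at most $1/(20\sqrt\nu)$ therefore changes the gradient by at most $1/10$ in this norm. The Hessian shrinks by a factor no smaller than $0.95$. The decrement stays below $1/4$, and one Newton step restores $1/9$. Since $\lambda_0/\lambda_1\le\Lambda/\sqrt\nu$, stage 3 takes $O(\sqrt\nu\ln(1+\Lambda/\sqrt\nu))$ steps.

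In stage 4, the minimizer $p=p(\eta)$ satisfies
$$\nabla F(p)+\Big(\eta+\frac w{1-\langle c,p\rangle}\Big)c+\lambda_1p=0 .$$
Take the inner product with $\bar p-p$. We have $\langle\nabla F(p),\bar p-p\rangle\le\nu$ and $\lambda_1\langle p,\bar p-p\rangle\le\nu/4$, and also $1-\langle c,p\rangle\le2|z^*|$. Hence
$$\langle c,p(\eta)\rangle-z^*\le\frac{2\nu}{\eta+\bar\eta},\qquad\text{where }\bar\eta:=\frac w{2|z^*|}. \tag{6.1}$$
By (6.1) and Lemma 3.1, an interval on which $\eta+\bar\eta$ doubles contributes at most $\sqrt{2\nu}$ to $L$. So $\eta+\bar\eta\ge2^I\bar\eta$ after $O(I\sqrt\nu)$ steps.

The current iterate $p$ satisfies $\|p-p(\eta)\|_{p(\eta)}\le1/7$. Its reflection through $p(\eta)$ is therefore feasible, so $\langle c,p\rangle-z^*$ is at most twice the bound in (6.1). Its error is thus at most $8\theta/2^I$. Since $8\theta/\epsilon\le4(\Lambda/\sqrt\nu)^{1/2}$, error $\epsilon$ is reached with $I=O(\ln(1+\Lambda/\sqrt\nu))$. Adding the four stages completes the proof. □

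## References

1. X. Allamigeon, S. Gaubert and N. Vandame. No self-concordant barrier interior point method is strongly polynomial. *STOC*, 2022.
2. S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. *NeurIPS*, 2019.
3. Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford and K. Tian. Acceleration with a ball optimization oracle. *NeurIPS*, 2020.
4. A. Deza, E. Nematollahi and T. Terlaky. How good are interior point methods? Klee–Minty cubes tighten iteration-complexity bounds. *Math. Program.* 113, 2008.
5. P. Dvurechensky and Yu. Nesterov. Global performance guarantees of second-order methods for unconstrained convex minimization. CORE Discussion Paper, 2018.
6. B. Grimmer. Radial subgradient method. *SIAM J. Optim.* 28, 2018.
7. B. Grimmer and N. Liu. Lower bounds for linear minimization oracle methods optimizing over strongly convex sets. arXiv:2602.22608, 2026.
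8. A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *J. Complexity* 10, 1994.
9. A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
10. Yu. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.
11. J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. *Math. Program.* 40, 1988. (The origin of the square-root bound generalized in [12].)
12. Yu. Nesterov and A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.
13. Yu. Nesterov and A. Nemirovski. Primal central paths and Riemannian distances for convex sets. *Found. Comput. Math.* 8, 2008.
14. Yu. Nesterov and M. J. Todd. On the Riemannian geometry defined by self-concordant barriers and interior-point methods. *Found. Comput. Math.* 2, 2002.
15. B. T. Polyak. A general method for solving extremum problems. *Soviet Math. Dokl.* 8, 1967.
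16. J. Renegar. *A Mathematical View of Interior-Point Methods in Convex Optimization*. SIAM, 2001.
17. J. Renegar. "Efficient" subgradient methods for general convex optimization. *SIAM J. Optim.* 26, 2016.
18. J. Renegar. Accelerated first-order methods for hyperbolic programming. *Math. Program.* 173, 2019.
19. M. J. Todd and Y. Ye. A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. *Ann. Oper. Res.* 62, 1996.
20. S. S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215, 2026.
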